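\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Complete minimal graphs that are not entire}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions to the minimal surface equation on proper subdomains of $\R^n$, for $n$ large, whose graphs are complete and area-minimizing.
\end{abstract}
\maketitle

\section{Introduction}
By Bernstein's theorem and its extensions due to Fleming, De Giorgi, Almgren and Simons (see \cite{G}), a solution on all of $\R^n$ to the minimal surface equation
\begin{equation}\label{MSE}
\operatorname{div}\left(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\right)=0
\end{equation}
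is affine when $n\le 7$. Nonlinear entire solutions for $n\ge 8$ were found by Bombieri-De Giorgi-Giusti \cite{BDG} and Simon \cite{Si1}. For general parametric elliptic functionals the counterexamples appear earlier: Mooney \cite{M} found one with $n=6$, and Mooney-Yang \cite{MY} reached the optimal dimension $n=4$.

The rigidity theorem holds equally for area-minimizing graphs over a domain $\Omega\subset\R^n$ that are \emph{complete}, meaning that $|u|\to\infty$ on $\partial\Omega$. This is the class that arises by compactness. A limit of solutions on larger and larger balls is a generalized solution in the sense of Miranda (\cite{Mi1}, \cite{Mi2}, \cite[Chapter 16]{G}), and it could a priori be finite on one region and infinite on another. Ruling this out is a main task in the known constructions of entire solutions. To our knowledge, it has not been known whether it can actually happen.

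The question is a qualitative form of the growth problem for \eqref{MSE}. The Harnack inequality of Bombieri-Giusti \cite{BG} bounds $|\nabla u(X)|$ by a polynomial in $|X|+|u(X)|$ on any complete area-minimizing graph. A long-standing conjecture, going back to \cite{BG}, is that entire solutions satisfy a polynomial bound in $|X|$ alone. Simon \cite{Si1} proved this under hypotheses on the tangent cone at infinity. In this paper we show that for complete graphs there is no bound in terms of $|X|$ at all, because $u$ can blow up at a finite distance.

\begin{thm}\label{Main}
For every sufficiently large $n$ there exist a domain $\Omega\subsetneq\R^n$ and a solution $u$ of \eqref{MSE} on $\Omega$ whose graph is complete and area-minimizing in $\R^{n+1}$. Moreover:
\begin{enumerate}
\item[(i)] $\partial\Omega$ is the disjoint union of two smooth entire area-minimizing hypersurfaces $\Gamma_+$ and $\Gamma_-$, and $u\to\pm\infty$ on $\Gamma_\pm$;
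\item[(ii)] $|\Omega\cap B_R|=o(R^n)$ as $R\to\infty$.
\end{enumerate}
\end{thm}

\noindent The solution has infinite boundary values like those of Jenkins-Serrin \cite{JS}, but its domain has no corners and its graph has no boundary. The graph lies on one side of the minimizing cylinder $\Gamma_-\times\R$ without being a cylinder, so the Liouville theorems of \cite{Si2} and \cite{ES} do not extend from cones to smooth minimizers (see Remark \ref{Cylinders}). Theorem \ref{Main} does not settle the growth conjecture for entire solutions (see Remark \ref{Growth}).

Our approach is to look for solutions on $\R^3\times\R^k$ that are radial in the last $k$ variables. When $k$ is large, the level sets of a steep solution behave like mean curvature flows in $\R^3$, with time running toward the subspace $\R^3\times\{0\}$. We make them follow Angenent's shrinking torus \cite{A}, timed to vanish before that subspace is reached. A slightly fatter torus closes its hole and a slightly thinner one does not. At the transition the solution has a critical point. Near that point the symmetry makes the problem low-dimensional, so the graph is regular there and keeps its horizontal tangent plane, however steep we make it elsewhere.

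Several of the ingredients have known models. The passage from an elliptic problem to a flow is related to Ilmanen's elliptic regularization \cite{I} and to the high-dimensional limits in \cite{D}. We build minimal ends by perturbing a cone, in the spirit of \cite{CHS} and \cite{C}. Our barriers are sub-calibrations in the sense of \cite{DP}, and they exploit large dimension as Lawlor's criterion \cite{L} does.

\section{Preliminaries}\label{Preliminaries}

\subsection{Minimizing Boundaries}\label{GMT}
The facts in this paragraph can be found in \cite{G}. On a ball $B$, equation \eqref{MSE} has a unique solution with given boundary data $g\in C^3(\partial B)$, and $|\nabla u|\le C(B)\|g\|_{C^2}$. Its subgraph minimizes perimeter in $B\times\R$. A sequence of perimeter-minimizing sets has a subsequence that converges in $L^1_{loc}$ to a minimizing set. The boundaries converge locally in the Hausdorff sense, and smoothly near regular points of the limit. The singular set of a minimizing boundary in $\R^N$ has dimension at most $N-8$.

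In particular, an $O(k)$-invariant minimizing boundary in $\R^l\times\R^k$ with $l\le 4$ is smooth away from $\R^l\times\{0\}$, since the orbits there have dimension $k-1\ge N-5$.

We also use two results of Bombieri-Giusti \cite{BG}. First, entire minimizing boundaries are connected. Second, if $\Sigma$ is a minimizing boundary in a ball $B_R\subset\R^{n+1}$ centered on $\Sigma$, with $n\ge3$, and $f>0$ is superharmonic on $\Sigma$, then
\begin{equation}\label{Harnack}
r^{-n}\int_{\Sigma\cap B_r}f\le C(n)\inf_{\Sigma\cap B_r}f\qquad\text{for } r\le c(n)R.
\end{equation}
On a minimal graph this applies to $\nu_{n+1}=(1+|\nabla u|^2)^{-1/2}$.

\subsection{Steep Graphs}
Where $\nabla\psi\ne0$ we let
$$\cN\psi:=\Delta\psi-\frac{D^2\psi(\nabla\psi,\nabla\psi)}{|\nabla\psi|^2}.$$
This is $|\nabla\psi|$ times the mean curvature of the level set. Hence
\begin{equation}\label{Geometric}
\cN(f\psi)=f\,\cN\psi\quad\text{on }\{\psi=0\},\qquad\text{for } f>0.
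\end{equation}

\begin{lem}\label{MP}
Let $u_j$ solve \eqref{MSE} in an open set, and assume that $u_j/j\to w$ locally uniformly. Let $W$ be one of the sets $\{w\ge c\}$, $\{w\le c\}$, with $c\in\R$. If $\psi\in C^2$ and $\psi|_W$ has a local maximum at $X_0$, then
$$\Delta\psi(X_0)-D^2\psi(X_0)(e,e)\le0$$
for some vector $e$ with $|e|\le1$. If $\nabla\psi(X_0)\ne0$, then $\cN\psi(X_0)\le0$.
\end{lem}
\begin{proof}
Replacing $u_j$ by $\pm(u_j-cj)$ and subtracting $|X-X_0|^4$ from $\psi$, we may assume that $W=\{w\ge0\}$ and that the maximum is strict. Let $\theta(t)=\min\{t,0\}^3$. On a small closed ball around $X_0$, the maximum points of $\psi+m\theta(w)$ tend to $X_0$ as $m\to\infty$. We can thus choose $j=j(m)$ so that $m/j\to0$ and $\psi+m\theta(u_j/j)$ has a local maximum at a point $X_m\to X_0$.

Let $e_m=\nabla u_j/\sqrt{1+|\nabla u_j|^2}$, evaluated at $X_m$. Contracting the Hessian with $I-e_m\otimes e_m$ and using \eqref{MSE} gives
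$$\Delta\psi-D^2\psi(e_m,e_m)+mj^{-2}\theta''(u_j/j)|e_m|^2\le0\quad\text{at }X_m.$$
The first claim follows, with $e$ a limit point of $e_m$. We also have $\nabla\psi=-(m/j)\theta'(u_j/j)\nabla u_j$ at $X_m$. If $\nabla\psi(X_0)\neq0$, this forces $|\nabla u_j(X_m)|\to\infty$ and $e=-\nabla\psi/|\nabla\psi|$.
\end{proof}

\subsection{Self-Similar Variables}\label{Variables}
We write points of $\R^3\times\R^k$ as $X=(x,y)$, and we set
$$\eps:=\frac2k,\qquad T:=\frac{|y|^2}{2k}.$$
Then $|\nabla T|^2=\eps T$, $D^2_yT=\frac\eps2I$ and $\Delta T=1$. For $\psi=\psi(x,T)$ it follows that
\begin{equation}\label{Crude}
|\cN\psi-\psi_T|\le C\left(|D_x^2\psi|+\sqrt{\eps T}\,|\nabla_x\psi_T|+\eps T|\psi_{TT}|+\eps|\psi_T|\right),
\end{equation}
with $C$ independent of $k$. Given $T_0\ge0$, on $\{T>T_0\}$ we define
$$\tau:=T-T_0,\qquad \xi:=\frac{x}{\sqrt\tau},\qquad s:=\log\tau,\qquad a:=\frac{\eps T}{\tau}=\eps(1+T_0e^{-s}).$$
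For $\psi=F(\xi,s)$, put $\dot F:=F_s-\frac12\xi\cdot\nabla F$ and $\ddot F:=(\dot F)\dot{\ }$, so that $\tau\psi_T=\dot F$ and $\tau^2\psi_{TT}=\ddot F-\dot F$. The chain rule gives $\tau\cN\psi=\cQ_aF$, where
\begin{equation}\label{Q}
\begin{split}
\cQ_aF:={}&\Delta F+\dot F+a(\ddot F-\dot F)\\
&-\frac{D^2F(\nabla F,\nabla F)+2a\dot F\,\nabla F\cdot\nabla\dot F+a^2\dot F^2(\ddot F-\dot F)+\frac12\eps a\dot F^3}{|\nabla F|^2+a\dot F^2}
\end{split}
\end{equation}
and $\nabla$, $D^2$, $\Delta$ act on $\xi\in\R^3$.

When $a=0$, the equation $\cQ_aF=0$ on $\{F=0\}$ is rescaled mean curvature flow with time $-s$. Its stationary solutions are the self-shrinkers, $H=\frac12\xi\cdot\nu$. When $T_0=0$ we have $a=\eps$, and the stationary solutions describe minimal cones in $\R^3\times\R^k$.

\section{Proof of Theorem \ref{Main}}\label{Proof}

\begin{lem}\label{Reduction}
Theorem \ref{Main} follows if, for one value of $k$ and $n=k+3$, there exist a compact set $K\subset\R^n$ and nonempty open sets $U_\pm\subset\R^n$ with
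$$\{y=0\}\subset U_-,\qquad |B_R\setminus(U_+\cup U_-)|=o(R^n),$$
and, for all large $R$, an $O(k)$-invariant solution $u_R$ of \eqref{MSE} on $B_R$ and a point $X_R\in K$ such that
$$u_R(X_R)=0,\qquad\nabla u_R(X_R)=0,\qquad \pm u_R\ge R\ \text{ on }U_\pm\cap B_R.$$
\end{lem}
\begin{proof}
Along a sequence $R\to\infty$ we have $X_R\to X_\infty\notin U_-$, and the subgraphs of $u_R$ converge to an $O(k)$-invariant minimizing set $E\subset\R^{n+1}$. It is the subgraph of a function $u:\R^n\to[-\infty,\infty]$. Since $y\ne0$ at $X_\infty$, the point $(X_\infty,0)$ is a regular point of $\partial E$, and the convergence near it is smooth. Thus $\nu_{n+1}\ge\frac12$ on the graph of $u_R$ in a ball of fixed size around $(X_R,0)$. By \eqref{Harnack}, for each $r$ and all large $R$ we have $|\nabla u_R|\le C(r)$ on the part of the graph that lies in $B_r$.

It follows that if $(X,t)\in\partial E$, then $u_R(X)\to t$ and the functions $u_R$ are uniformly Lipschitz near $X$. Hence $\partial E$ is the graph of $u$ over an open set $\Omega$, on which $u$ solves \eqref{MSE}, and $|u|=\infty$ almost everywhere else. Since $\partial E$ is closed and connected, $\Omega$ is a domain and $|u|\to\infty$ on $\partial\Omega$. The domain is disjoint from $U_\pm$, which gives (ii).

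Let $P=\{u=+\infty\}$ and $N=\{u=-\infty\}$. The downward and upward translates of $E$ converge to $P\times\R$ and to the complement of $N\times\R$, so $P$ and $N$ minimize perimeter. They are $O(k)$-invariant, and they contain $U_+$ and $U_-$ respectively. Their boundaries $\Gamma_+$ and $\Gamma_-$ are therefore nonempty and avoid $\{y=0\}$, so they are smooth and connected. If they touched they would coincide by the strong maximum principle, leaving no room for $\Omega$. Thus they are disjoint, and $\Omega$ is a dense open subset of the region between them.

Finally, if $X_i\in\Omega$, $X_i\to X$ and $u(X_i)\to\pm\infty$, then $X\in\Gamma_\pm$ by the Hausdorff convergence of the translates of $\partial E$. So $\Omega$ is the whole region between $\Gamma_+$ and $\Gamma_-$, and (i) holds. Larger dimensions are obtained by adding variables on which $u$ does not depend.
\end{proof}

We first find a minimal cone modeled on a shrinking torus. We adapt the shooting argument of \cite{A}, with a concavity property of the type used in \cite{KM}, so that it survives perturbation without any nondegeneracy assumption. Below, ``the axis'' is $\{\xi_1=\xi_2=0\}$, and $O(2)$ acts on the first two coordinates.

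\begin{lem}\label{Torus}
Along a sequence $k\to\infty$ there are embedded tori of revolution $M_\eps\subset\R^3$ that are stationary solutions for $\cQ_\eps$, and converge smoothly to an embedded self-shrinking torus $M$ disjoint from the axis.
\end{lem}
\begin{proof}
Let $r=|(\xi_1,\xi_2)|$ and $h=\xi_3$. The equation prescribes the curvature of the profile curve in $\{r>0\}$ as a function of its position and direction. This ODE is invariant under $h\to-h$, and it converges locally smoothly to the shrinker ODE as $\eps\to0$. For graphs $h=g(r)$ and $r=f(h)$ the latter reads
\begin{equation}\label{ODE}
\frac{g''}{1+g'^2}=\left(\frac r2-\frac1r\right)g'-\frac g2,\qquad \frac{f''}{1+f'^2}=\frac1f-\frac f2+\frac h2f'.
\end{equation}
With $\mu=re^{-r^2/4}$ and $S=g'/\sqrt{1+g'^2}$, the first equation is
\begin{equation}\label{Flux}
(\mu S)'=-\frac{\mu g}{2\sqrt{1+g'^2}}.
\end{equation}

\emph{Step 1: The shooting function.} At a zero of $g''$, differentiating \eqref{ODE} gives $g'''=(1+g'^2)g'/r^2$. Hence, if $g'(r_0)=0$ and $g(r_0)>0$, then $g''<0$ on the whole interval of existence: a first zero of $g''$ on either side of $r_0$ would give $g'''$ the wrong sign. At a vertical tangent the curvature vanishes only if the curve is the line $r=\sqrt2$.

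For $\ell\ge2$, consider the solution that leaves $(\ell,0)$ vertically upward. It bends toward the axis, as a graph with $g'<0$. Let $I$ be the set of $\ell$ for which this graph reaches a horizontal tangent, at a point $(r_0,h_0)$ with $r_0>0$. The solution with $\ell=2$ is a circle centered at the origin, so $2\notin I$. By strict concavity $I$ is open.

For $\ell\in I$, continue to the left of $r_0$ until either $h=0$ or the tangent is vertical. This happens at positive distance from the axis, because by \eqref{Flux} the quantity $\mu S\le\mu$ is positive and increases as we move left. Let $b(\ell)=h-\alpha$ at the stopping point, where $\alpha$ is the angle between the tangent and the vertical. Both $h$ and $\alpha$ decrease at a nonzero rate there, so $b$ is continuous. It vanishes exactly when the arc meets $\{h=0\}$ orthogonally.

\emph{Step 2: Large $\ell$ belong to $I$ and have $b(\ell)<0$.} As long as $g'<0$ and $r\ge2$, equation \eqref{Flux} gives
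\begin{equation}\label{Flux2}
\mu(r)|S(r)|=\mu(\ell)-\int_r^\ell\frac{\mu g}{2\sqrt{1+g'^2}}.
\end{equation}
In particular $|S|\le\mu(\ell)/\mu(r)\le e^{-\ell(\ell-r)/8}$, so the curve remains a graph and $g\le4\pi/\ell$. Its curvature is at most $\ell$, so $g\ge c/\ell$ for $r\le\ell-1$. Since $\mu(\ell)=o(1/\ell)$, the right side of \eqref{Flux2} would be negative for fixed $r$ and large $\ell$. Thus large $\ell$ belong to $I$, with $r_0\to\infty$ and $h_0\to0$.

Suppose that $b(\ell)\ge0$ along a sequence $\ell\to\infty$. Then $g$ is nonnegative, increasing and concave on an interval $(r_1,r_0)$, with a vertical tangent at $r_1$. By \eqref{ODE} we have $r_1\le\sqrt2$. Since $h_0\to0$ and the curvature is locally bounded in $\{r>0\}$, we must have $r_1\to0$. A subsequence of $g/g(1)$ then converges to a positive nondecreasing solution of $(\mu\bar g')'=-\mu\bar g/2$ on $(0,\infty)$. The function $\mu\bar g'$ is nonnegative and strictly decreasing, so $\bar g'\ge c/r$ near $0$. This contradicts $\bar g>0$.

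\emph{Step 3: A sign change.} Fix $\ell_1\in I$ with $b(\ell_1)<0$, and let $\ell_*\notin I$ be the left endpoint of its component in $I$. The solution through $(\ell_*,0)$ has nonzero initial curvature. By concavity, $h_0$ therefore stays between positive constants as $\ell\downarrow\ell_*$. It follows that $r_0\to0$, since otherwise $\ell_*\in I$.

To the left of $r_0$ the arc is a graph $r=f(h)$ with $0<f\le r_0$, $f'\ge0$ and $h\ge0$. For $r_0\le1$, equation \eqref{ODE} gives $f''\ge1/(2r_0)$, so this part of the arc descends by at most $2r_0$. Hence $b(\ell_2)>0$ for some $\ell_2\in(\ell_*,\ell_1)$.

The arcs with $\ell\in[\ell_2,\ell_1]$ form a compact family in $\{r>0\}$ with nonvanishing curvature. For small $\eps$, the shooting function of the perturbed ODE is thus defined and continuous on $[\ell_2,\ell_1]$, and it changes sign. At a zero, reflection in $\{h=0\}$ gives a smooth closed strictly convex curve, which generates $M_\eps$. We conclude by taking a subsequence along which the zeros converge.
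\end{proof}

From now on $k$ belongs to this sequence, and $c$, $C$ denote positive constants that depend only on $M$. Let $d$ be the signed distance to $M$, negative inside, and let $\pi$ be the nearest point projection. For a small function $v$ on $M\times\R$ we define
$$\mathcal E_a(v)(p,s):=-\cQ_a(d-v\circ\pi)\big(p+v(p,s)\nu(p),\,s\big).$$
With $a=\eps(1+T_0e^{-s})$, the equation $\mathcal E_a(v)=0$ says that $\{d=v\circ\pi\}$ is a minimal hypersurface in $\R^3\times\R^k$. The torus $M_\eps$ is the normal graph of a function $v_\eps$ on $M$, with $\mathcal E_\eps(v_\eps)=0$ and $v_\eps\to0$ smoothly. The next lemma provides the fat and thin tori described in the introduction.

\begin{lem}\label{Ends}
There are positive constants $T_0$ and $c_0\le C_0$, depending only on $M$, with the following property. If $A>0$ is small and $k$ is large depending on $A$, then $\mathcal E_a(v)=0$ has $O(2)$-invariant solutions $v^-<v^+$ on $M\times[0,\infty)$ such that
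$$\|v^\pm\|_{C^4}\le C_0A,\qquad\pm v^\pm(\cdot,1)\ge c_0A,$$
and $v^\pm(\cdot,s)\to v_\eps$ uniformly as $s\to\infty$.
\end{lem}
\begin{proof}
All functions below are $O(2)$-invariant. By \eqref{Q},
$$\mathcal E_a(v)=v_s+\mathcal S(v)+(a+a^2B_0)v_{ss}+aB_1\cdot\nabla v_s+aB_2.$$
Here the $B_i$ are smooth functions of $(\eps,a,p,v,\nabla v,\nabla^2v,v_s)$, and $\mathcal S$ is the shrinker operator. It is a smooth function of $(p,v,\nabla v,\nabla^2v)$ that vanishes at $v=0$, with linearization
$$L=\Delta_M-\tfrac12\xi\cdot\nabla+|II|^2+\tfrac12.$$
The operator $L$ is self-adjoint for the weight $e^{-|\xi|^2/4}$. Its eigenvalues satisfy $\lambda_1>\lambda_2\ge\dots\to-\infty$ and $\lambda_1\ge\frac12$, and its first eigenfunction $\phi_1$ is positive. We write
$$\mathcal E_a(v)=\mathcal Pv+\mathcal R_a(v),\qquad \mathcal P:=\eps\partial_s^2+\partial_s+L.$$

\emph{Step 1: Linear estimate.} Fix $\beta\in(0,\frac12)$ that is not an eigenvalue, and let $\gamma$ be either $\beta$ or $\lambda_1+\beta/2$. Set $\|f\|_\gamma:=\|e^{\gamma s}f\|_{H^6(M\times\R)}$ and
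$$[z]_\gamma:=\sum_{i=0}^2\|\nabla^iz\|_\gamma+\|z_s\|_\gamma+\sqrt\eps\,\|\nabla z_s\|_\gamma+\eps\|z_{ss}\|_\gamma.$$
On $e^{(i\omega-\gamma)s}$ times an eigenfunction with eigenvalue $\lambda_m$, the operator $\mathcal P$ acts as multiplication by
$$(\lambda_m-\gamma+\eps\gamma^2-\eps\omega^2)+i\omega(1-2\eps\gamma).$$
For small $\eps$ the imaginary part has size at least $|\omega|/2$. The real part has size at least $c(1+|\lambda_m|)$ when $|\omega|\le1$, and at least $|\lambda_m|+\eps\omega^2-C$ for all $\omega$. The modulus is thus at least $c(1+|\lambda_m|+|\omega|+\eps\omega^2)$. By Plancherel's theorem, $\mathcal P$ has an inverse with
$$[\mathcal P^{-1}f]_\gamma\le C\|f\|_\gamma.$$

\emph{Step 2: Correcting an approximate solution.} Let $\chi_1(s)$ be a smooth cutoff that vanishes for $s\le-2$ and equals $1$ for $s\ge-1$, and let $\chi_2(s)=\chi_1(s-1)$. Let $\chi$ be either of these. Suppose that $[V-v_\eps]_\beta$, $[z]_\gamma$ and $[z']_\gamma$ are at most a small number $\delta$. Since $H^6$ is an algebra and the weights are bounded below on the support of $\chi$, we have
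$$\big\|\chi\big(\mathcal R_a(V+z)-\mathcal R_a(V+z')\big)\big\|_\gamma\le C(\delta+T_0+o(1))[z-z']_\gamma$$
as $\eps\to0$. Indeed, $\mathcal S-L$ contributes $C\delta+o(1)$, the term $(a-\eps)v_{ss}$ contributes $CT_0$, and the terms containing the $B_i$ contribute $C\sqrt\eps$.

Fix $\delta$ and $T_0$ small. If $\|\chi\mathcal E_a(V)\|_\gamma$ is small enough, the contraction principle gives a solution of
$$\mathcal Pz=-\chi\big(\mathcal E_a(V)+\mathcal R_a(V+z)-\mathcal R_a(V)\big),\qquad[z]_\gamma\le C\|\chi\mathcal E_a(V)\|_\gamma.$$
Then $\mathcal E_a(V+z)=0$ where $\chi=1$.

\emph{Step 3: The two solutions.} We first take $V=v_\eps$, $\gamma=\beta$ and $\chi=\chi_1$. Since $a-\eps=\eps T_0e^{-s}$, we have $\|\chi_1\mathcal E_a(v_\eps)\|_\beta\le C\eps$. We obtain a solution $v^0$ on $\{s\ge-1\}$ with $[v^0-v_\eps]_\beta\le C\eps$.

The linearization $J$ of $\mathcal E_\eps$ at $v_\eps$ has coefficients that are independent of $s$ and converge smoothly to those of $\partial_s+L$. Since $\lambda_1$ is simple, the implicit function theorem gives $\lambda\in\R$ and a function $\phi$ on $M$ with $J(e^{-\lambda s}\phi)=0$, such that $\lambda\to\lambda_1$ and $\phi\to\phi_1$ smoothly as $\eps\to0$. Let $z_\pm=\pm A\chi_1e^{-\lambda s}\phi$. On $\{s\ge-1\}$ we have
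$$\mathcal E_a(v^0+z_\pm)=\int_0^1\big(D\mathcal E_a(v^0+tz_\pm)-J\big)z_\pm\,dt.$$
On this set the coefficients of the operator in parentheses have $\|\cdot\|_\beta$ norm at most $C(A+\eps)$. For small $\eps$ the number $\gamma=\lambda_1+\beta/2$ lies between $\lambda$ and $\lambda+\beta$, so
$$\|\chi_2\mathcal E_a(v^0+z_\pm)\|_\gamma\le CA(A+\eps).$$
Step 2 and Sobolev embedding now give solutions $v^\pm$ on $\{s\ge0\}$ with
$$\big|v^\pm-v^0\mp Ae^{-\lambda s}\phi\big|\le CA(A+\eps)e^{-\lambda s},$$
and with the same bound for derivatives up to order four. Thus $\pm(v^\pm-v^0)\ge cAe^{-\lambda s}$ for small $A$ and $\eps$. Since $v^0\to0$ in $C^4(M\times[0,\infty))$ as $\eps\to0$, the lemma follows.
\end{proof}

We next construct barriers. Fix $\delta_0>0$ so that $\{|d|\le3\delta_0\}$ is a tubular neighborhood of $M$ disjoint from the axis, and $\rho\ge1$ so that it is contained in $B_\rho$. Let $\zeta$ be a smooth odd function with $\zeta'>0$ on $(-\delta_0,\delta_0)$ and $\zeta=1$ on $[\delta_0,\infty)$. For $C_0A\le\delta_0$ we put
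$$F^0(\xi):=\zeta(d),\qquad F^\pm(\xi,s):=\zeta(d-v^\pm\circ\pi),$$
extended by the sign of $d$ outside the tubular neighborhood. These functions equal $1$ on the axis and outside $B_\rho$, and their $C^4$ norms are at most $C$. For $\Lambda>0$, $\sigma<0$ and $x_0\in\R^3$ we let
\begin{align*}
\psi^\pm_\Lambda&:=e^{\Lambda s}F^\pm(\xi,s)&&\text{on }\{s\ge0\},\\
\psi_{\Lambda,\sigma,x_0}&:=e^{\Lambda(s-\sigma)}F^0\left(\frac{x-x_0}{\sqrt\tau}\right)&&\text{on }\{\sigma\le s\le1\}.
\end{align*}
Each has absolute value at most $1$ at the lower end of its range of $s$.

\begin{lem}\label{Barriers}
There is $\Lambda_0$, depending only on $M$, with the following property. Let $\Lambda\ge\Lambda_0$, and let $k$ be large depending on $A$, $\Lambda$ and $\sigma$. If $\psi$ is one of the above functions, then $\nabla\psi\ne0$ and $\psi\,\cN\psi>0$ wherever $|\psi|>1$.
\end{lem}
\begin{proof}
Up to a translation in $x$ and a constant factor, $\psi=e^{\Lambda s}F$ with $F=F^\pm$ or $F^0$. Let $q=\tau e^{-\Lambda s}\cN(e^{\Lambda s}F)$. We write $o(1)$ for quantities that tend to zero uniformly as $k\to\infty$ with $\Lambda$ and $\sigma$ fixed. In particular $a=o(1)$.

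Where $|F|\ge\frac12$, we use that $\tau e^{-\Lambda s}(e^{\Lambda s}F)_T=\Lambda F+\dot F$ and $|\dot F|\le C$. For large $\Lambda$ this shows that $\nabla\psi\neq0$. By \eqref{Crude} we also have $|q-\Lambda F|\le C+o(1)$, so $q$ has the sign of $F$.

Where $|F|\le\frac12$, we have $|\nabla_\xi F|\ge c$. By \eqref{Q}, the difference $q-\cQ_aF-\Lambda F$ is $a$ times a smooth function of $(\eps,a,\Lambda,\xi)$ and the $2$-jet of $F$. By \eqref{Geometric}, it vanishes when the value of $F$ in this jet is replaced by zero. It is therefore $o(1)|F|$. Next, $\cQ_aF$ is uniformly Lipschitz in $\xi$ on this region. On $\{F=0\}$ it vanishes if $F=F^\pm$, and it is $O(a)$ if $F=F^0$. Thus
$$|q-\Lambda F|\le C|F|\ \text{ if }F=F^\pm,\qquad|q-\Lambda F|\le C|F|+o(1)\ \text{ if }F=F^0.$$
In the second case $|\psi|>1$ implies that $|F|\ge e^{-\Lambda(1-\sigma)}$. In both cases $q$ has the sign of $F$ when $\Lambda$, and then $k$, are large.
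\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
We choose the constants in the following order.
\begin{itemize}
\item Let $\tau_1=T_0/(2\rho^2)$ and $\sigma_1=\log(\tau_1/2)$.
\item Take $A$ small, and in particular so that $\zeta(2C_0A)\le e^{-\Lambda_0(1-\sigma_1)}$.
\item Let $\tau_2=(c_0A/4\rho)^2$ and $\sigma_2=\log(\tau_2/2)$.
\item Take $\Lambda_1\ge\Lambda_0$ with $e^{-\Lambda_1}\le\zeta(c_0A/2)$.
\item Fix $k$ so large that Lemma \ref{Ends} holds, and Lemma \ref{Barriers} applies to $\psi^\pm:=\psi^\pm_{\Lambda_1}$ and to $\psi_{\Lambda_0,\sigma_i,x_0}$ for $i=1,2$.
\end{itemize}

Let $R$ be large, so that $|x|$ is large on $\partial B_R\cap\{\tau\le e\}$. Since $v^-<v^+$, a partition of unity gives an $O(2)\times O(k)$-invariant function $g\in C^3(\partial B_R)$ such that $g<0$ on $\{\tau\le e\}$, and such that on $\{\tau\ge1\}$
$$\operatorname{sign}g=-\operatorname{sign}F^+,\qquad\operatorname{sign}(g-1)=-\operatorname{sign}F^-.$$
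Let $u_j$ solve \eqref{MSE} on $B_R$ with boundary data $jg$. By uniqueness it has the symmetries of $g$. The functions $u_j/j$ are uniformly Lipschitz, so a subsequence converges uniformly on $\overline{B_R}$ to a function $w$ with $w=g$ on $\partial B_R$.

We locate the level sets of $w$ using Lemmas \ref{MP} and \ref{Barriers}. They show that if $\psi$ is one of our barriers, then the restriction of $\pm\psi$ to $\{w\ge c\}$ or $\{w\le c\}$ cannot have a maximum larger than $1$, except on $\partial B_R$ or at the upper end of the range of $s$.

\emph{Step 1: The region $s\ge0$.} By the choice of $g$, on $\{s\ge0\}$ we get
\begin{equation}\label{Trap}
\begin{aligned}
\psi^+&\le1\ \text{ on }\{w\ge0\},&\qquad\psi^+&\ge-1\ \text{ on }\{w\le0\},\\
\psi^-&\le1\ \text{ on }\{w\ge1\},&\psi^-&\ge-1\ \text{ on }\{w\le1\}.
\end{aligned}
\end{equation}
By Lemma \ref{Ends} and the choice of $\Lambda_1$, on the slice $\{s=1\}$ this gives
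\begin{equation}\label{Slice}
\begin{gathered}
d(\xi)\le2C_0A\ \text{ on }\{w\ge0\},\\
d(\xi)\ge\tfrac12c_0A\ \text{ on }\{w\le0\},\qquad d(\xi)\le-\tfrac12c_0A\ \text{ on }\{w\ge1\}.
\end{gathered}
\end{equation}

\emph{Step 2: The set $\{w\ge0\}$ stays away from $\{y=0\}$.} This set does not meet $\partial B_R\cap\{\tau\le e\}$. By \eqref{Slice} and the choice of $A$, on it we have $\psi_{\Lambda_0,\sigma_1,0}\le1$ when $s=1$, and hence for $\sigma_1\le s\le1$. Together with \eqref{Trap} this shows that
\begin{equation}\label{Outer}
|\xi|<\rho\ \text{ and $\xi$ is not on the axis,}\qquad\text{on }\{w\ge0\}\cap\{\tau\ge\tau_1\}.
\end{equation}
The function $\varphi=|x|^2-T$ satisfies $\Delta\varphi=5$ and $D^2\varphi\le2I$. By Lemma \ref{MP}, its restriction to a set $\{w\ge c\}$ has no local maximum in $B_R$. By \eqref{Outer} we have $\varphi\le-T_0/2$ on $\{w\ge0\}\cap\{\tau=\tau_1\}$. Therefore
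\begin{equation}\label{Inner}
T\ge|x|^2+T_0/2\qquad\text{on }\{w\ge0\}\cap\{T\le T_0+\tau_1\}.
\end{equation}
Let $Z=\{x_1=x_2=0\}\cap\overline{B_R}$. By \eqref{Outer} and \eqref{Inner}, the set $Z\cap\{w\ge0\}$ lies in the compact set
$$K:=\{|x|^2+T_0/2\le T\le T_0+\tau_1\}.$$

\emph{Step 3: We have $0<\max_Zw<1$.} Let $|x_0|\le c_0A/4=\rho\sqrt{\tau_2}$, and write $\psi=\psi_{\Lambda_0,\sigma_2,x_0}$. By \eqref{Slice}, when $s=1$ the function $\psi$ is positive on $\{w\le0\}$ and negative on $\{w\ge1\}$. On $\partial B_R\cap\{\sigma_2\le s\le1\}$ we have $w<0$ and $\psi>0$. Hence
\begin{equation}\label{Translates}
\psi\ge-1\ \text{ on }\{w\le0\},\qquad\psi\le1\ \text{ on }\{w\ge1\},\qquad\text{for }\sigma_2\le s\le1.
\end{equation}
Pick $\xi_0$ with $F^0(\xi_0)=-1$ and take $x_0=-\sqrt{\tau_2}\,\xi_0$. At the points with $x=0$ and $\tau=\tau_2$ we have $\psi=-2^{\Lambda_0}<-1$, so $w>0$ there. These points lie in $Z$, so $\max_Zw>0$.

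Taking $x_0=0$ in \eqref{Translates} and using \eqref{Outer}, we see that $\{w\ge1\}$ does not meet $Z\cap\{\tau\ge\tau_2\}$. A point of $\{w\ge1\}$ with $\tau=\tau_2$ would satisfy $|x-x_0|<\rho\sqrt{\tau_2}$ for every $|x_0|\le\rho\sqrt{\tau_2}$, which is impossible. It follows that $\{w\ge1\}\cap\{T\le T_0+\tau_2\}$ is empty, since otherwise $\varphi$ would have a local maximum on $\{w\ge1\}$. Thus $\max_Zw<1$.

\emph{Step 4: Conclusion.} Define open sets, independent of $R$, by
$$U_-:=\{T<T_0/2\}\cup\{|x|^2>\rho^2T\}\cup\{s>0,\ \psi^+>1\},\qquad U_+:=\{s>0,\ \psi^-<-1\}.$$
Both are nonempty, and $\{y=0\}\subset U_-$. By \eqref{Trap}, \eqref{Outer} and \eqref{Inner} we have $w<0$ on $U_-\cap B_R$ and $w>1$ on $U_+\cap B_R$. If $X\to\infty$ outside $U_+\cup U_-$, then $s\to\infty$ and $\xi$ approaches $M_\eps$, because $v^\pm\to v_\eps$. So the complement of $U_+\cup U_-$ lies within distance $o(|X|)$ of the cone $\{x\in\sqrt T\,M_\eps\}$, and its volume in $B_R$ is $o(R^n)$.

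For $j$ large, let $X_R$ be a point where $u_j|_Z$ attains its maximum. Then $w(X_R)>0$, so $X_R\in K$. The derivatives of $u_j$ along $Z$ vanish at $X_R$, and those normal to $Z$ vanish by $O(2)$-invariance. Finally, $u_j(X_R)/j\to\max_Zw\in(0,1)$. For $j$ large depending on $R$, the function $u_R:=u_j-u_j(X_R)$ thus satisfies $\pm u_R\ge R$ on $U_\pm\cap B_R$. The theorem follows from Lemma \ref{Reduction}.
\end{proof}

\begin{rem}\label{Cylinders}
Simon \cite{Si2} and Edelen-Sz\'ekelyhidi \cite{ES} proved Liouville theorems which say, under suitable hypotheses, that a minimizing hypersurface on one side of $C\times\R^l$ is itself a cylinder. Here $C$ is a minimizing cone with an isolated singularity. Theorem \ref{Main} shows that this is false if $C$ is replaced by the smooth minimizer $\Gamma_-$, although for $n=k+3$ this minimizer is asymptotic to such a cone. Indeed, by Step 4 the hypersurfaces $\Gamma_+$ and $\Gamma_-$ both have the tangent cone $\{x\in\sqrt T\,M_\eps\}$ at infinity. Its link is diffeomorphic to $\mathbb S^1\times\mathbb S^1\times\mathbb S^{k-1}$.
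\end{rem}

\begin{rem}\label{Growth}
The monotonicity formula, the inequality \eqref{Harnack} and the positivity of $\nu_{n+1}$ all hold on our example. These tools alone therefore cannot give a bound for $|\nabla u|$ in terms of $|X|$, and a proof of the growth conjecture must use that $u$ is finite everywhere. Our construction produces blow-up at a single scale, and it does not give an entire solution of superpolynomial growth.
\end{rem}

\begin{rem}\label{Dimension}
We have not made the dimension in Theorem \ref{Main} explicit. No example exists for $n\le7$, and we do not know whether one exists for $n=8$.
\end{rem}

\end{document}
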